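\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\Qpbar}{\bar{\mathbb{Q}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tp}{\mathsf{T}}

\begin{document}

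\title[Gouv\^ea's distribution in higher rank]{Gouv\^ea's distribution in higher rank via Dickson invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime and let $G$ be a definite unitary group in $n\geq 3$ variables, unramified at all finite places and isomorphic to $\GL_n(\bQ_p)$ at a place $\frp$. Consider the eigenforms on $G$ of weight $\Sym^k$ and of a fixed small level which is hyperspecial at $\frp$ and at the inert places. We prove that, as $k\to\infty$, the slopes of their Hecke polynomials at $\frp$, divided by $k$, become uniformly distributed in the simplex $x_1\geq 0$, $x_{l+1}\geq px_l$, $x_1+\cdots+x_n=1$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a prime number $p$ and an isomorphism $\Qpbar\simeq\bC$. The valuation $v_p$ and the absolute value of $\Qpbar$ are scaled so that $v_p(p)=1$ and $|p|=p^{-1}$. We put $[j]=(p^j-1)/(p-1)$ and $[j]!=[1][2]\cdots[j]$.

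Let $f$ be an elliptic eigenform of weight $k$ and level $\Gamma_0(N)$ with $p\nmid N$. Its slopes are the valuations of the two roots of $X^2-a_p(f)X+p^{k-1}$. Gouv\^ea found experimentally that the smaller one rarely exceeds $(k-1)/(p+1)$. He conjectured that, after division by $k-1$, it becomes uniformly distributed in $[0,1/(p+1)]$ as $k\to\infty$ (\cite{Go}, \cite[Conjecture 2.1.1]{BG}). This is implied by the ghost conjecture of Bergdall and Pollack (\cite{BP}). For $p\geq 11$ it was proved by Liu, Truong, Xiao and Zhao for the forms with a given residual representation which is reducible and sufficiently generic at $p$ (\cite{LTXZ}; see \cite{Wa} for less generic cases).

The same question can be asked for groups of higher rank, and much less is known there. For definite unitary groups, Chenevier and Ye bounded Newton polygons of $U_p$ operators (\cite{Ch}, \cite{Ye}), and Loeffler computed slopes on $\mathrm{U}(3)$, in particular in the weights $(k,0,0)$ (\cite{Lo}). Buzzard and Gee pointed out that in higher rank the local Galois representation is no longer determined by the weight and the Hecke polynomial, and for this reason they doubted that the finer conjectures on slopes have simple analogues (\cite[Subsection 4.1]{BG}). We know of no previous determination of the limiting distribution of the slopes of Satake parameters for a group of type $A_{n-1}$ with $n\geq 3$.

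The purpose of this paper is to determine this distribution for the weights $\Sym^k$, for every $n\geq 3$ and every $p$, with no hypothesis on residual representations. Other families of highest weights are not treated.

We work in the following standard setting (see \cite{Gu}). Let $F$ be a CM field which is unramified at all finite places over its maximal totally real subfield $F^+$. Let $G$ be the unitary group of a totally definite Hermitian form on $F^n$, and suppose that $G$ is quasi-split at all finite places. Let $\frp$ be a place of $F^+$ which splits in $F$ and satisfies $F^+_\frp=\bQ_p$. A place of $F$ above $\frp$ gives an embedding $F\subseteq\bQ_p$ and an identification $G(F^+_\frp)=\GL_n(\bQ_p)$. Let $U=\prod_v U_v$ be a compact open subgroup of $G(\bA^\infty_{F^+})$ such that $U_\frp$ is $K=\GL_n(\bZ_p)$, the group $U_v$ is hyperspecial for every inert $v$, and $G(F^+)\cap gUg^{-1}=1$ for all $g$. Put
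\[
S_k=\{f:G(F^+)\backslash G(\bA^\infty_{F^+})\to\Sym^k\bZ_p^n\mid f(gu)=u_\frp^{-1}f(g)\text{ for }u\in U\}.
\]
Let $\nu_i(s)=\diag(s,\ldots,s,1,\ldots,1)$, where $s$ occurs $i$ times. The operators
\[
(T_if)(g)=\sum_{\gamma\in K\nu_i(p)K/K}\gamma f(g\gamma)\qquad(0\leq i\leq n)
\]
are simultaneously diagonalizable on $S=S_k\otimes\Qpbar$. For a common eigenvector $f$ with eigenvalues $T_i(f)$, the slopes $s_1(f)\leq\cdots\leq s_n(f)$ are the valuations of the roots of the Hecke polynomial
\[
H_f(X)=\sum_{i=0}^n(-1)^ip^{i(i-1)/2}T_i(f)X^{n-i}.
\]
Our result reads as follows.

\begin{thm}\label{main}
Let $n\geq 3$ and let $f$ run through a basis of $S_k\otimes\Qpbar$ consisting of eigenvectors of $T_1,\ldots,T_n$. As $k\to\infty$, the points $k^{-1}(s_1(f),\ldots,s_n(f))$ become equidistributed with respect to the normalized Lebesgue measure on the simplex
\[
\Delta_n=\{x\in\bR^n\mid x_1\geq 0,\ x_{l+1}\geq px_l\ (1\leq l<n),\ x_1+\cdots+x_n=1\}.
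\]
Moreover, the points $k^{-1}(v_p(T_i(f)))_{1\leq i<n}$ become equidistributed with respect to the image $\mu_0$ of this measure under $x\mapsto(x_1+\cdots+x_i)_{1\leq i<n}$.
\end{thm}

Thus, for almost all eigenforms and up to $o(k)$, each slope is at least $p$ times the preceding one. The simplex $\Delta_2$ is Gouv\^ea's interval, and $\Delta_3$ is the triangle with vertices $(0,0,1)$, $(0,1,p)/[2]$ and $(1,p,p^2)/[3]$. For a single Hecke operator we obtain the following.

\begin{cor}\label{maincor}
For $0\leq s\leq 1/[n]$, the proportion of the eigenforms with $v_p(T_1(f))>sk$ tends to $(1-[n]s)^{n-1}$. For $1\leq i<n$, the proportion of those with $v_p(T_i(f))>sk$ tends to zero if and only if $s\geq(p^i-1)/(p^n-1)$.
\end{cor}

The proof has three steps. First, lifts of the Dickson invariants give a basis of $S_k$ whose elements $b$ carry labels $t_i(b)$ such that $T_ib$ is divisible by $p^{t_i(b)}$. The normalized labels are distributed according to $\mu_0$, so the theorem says that the resulting lower bound for the Newton polygons is asymptotically attained. Second, we show that the invariant bilinear form on $\Sym^k$ is nearly perfect on each step of the filtration by labels (Theorem \ref{orth}). For this we write the form as a Haar integral on $\GL_n$ and push it forward along a lift of the Lang map, where the assertion becomes Schur orthogonality. It follows that the powers $T_i^m$, for $m$ up to $\log^3k$, shrink most vectors no more than the labels predict. Third, to pass from powers to eigenvalues we must exclude very deep congruences between eigenforms. Rankin--Selberg theory and the product formula show that their depth is $O(k\log k)$ on average (Proposition \ref{cong}).

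Two of these devices have earlier sources. The use of the Lang map to transport the Peter--Weyl filtration to the invariants of a finite group of Lie type appears, in characteristic $p$, in the work of Bendel, Nakano and Pillen (\cite{BNP}). The bound for the index of a Hecke algebra by the archimedean size of a small spanning set was used for elliptic modular forms by Murty and Pasten (\cite{MP}).

Throughout, $k$ is sufficiently large and implied constants depend only on $F,G,\frp$ and $U$. We put
\[
\delta=k^{2/3},\qquad M=\lceil k^{1/2}\rceil.
\]

\section{Review of Dickson invariants and base change}

\subsection{Dickson invariants}

In this subsection and in Section \ref{SecOrth}, any $n\geq1$ is allowed. We identify $\Sym^d\bZ_p^n$ with the degree $d$ part $V_d$ of $\bZ_p[x_1,\ldots,x_n]$, with the action $(\gamma v)(x)=v(\gamma^\tp x)$. We extend scalars to $\Qpbar$ without changing the notation, and $|v|$ denotes the largest absolute value of a coefficient of $v$. Define a symmetric form on $V_d$ by declaring distinct monomials to be orthogonal and putting $\langle x^\alpha,x^\alpha\rangle=\alpha!/d!$. Then $\langle\gamma v,v'\rangle=\langle v,\gamma^\tp v'\rangle$. A power of $p$ dividing $\binom{d}{a}$ is at most $\max(d,1)$, and hence
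\begin{equation}\label{form}
|v|\leq\max_{|v'|\leq1}|\langle v,v'\rangle|\leq k^n|v|\qquad(v\in V_d,\ d\leq k).
\end{equation}

For $0\leq j\leq n$, let $Q_j$ be the elementary symmetric polynomial of degree $p^n-p^j$ in the $p^n$ linear forms $\ell=\sum c_lx_l$ with $c_l\in\{0,\ldots,p-1\}$. Then
\[
\prod_\ell(X+\ell)\equiv\sum_{j=0}^nQ_jX^{p^j}\pmod p.
\]
By Dickson's theorem (\cite{Di}, \cite{Wi}), the reductions of $Q_0,\ldots,Q_{n-1}$ freely generate the ring of $\GL_n(\bF_p)$-invariants in $\bF_p[x]$, and $\bF_p[x]$ is free of rank $\#\GL_n(\bF_p)$ over this ring. Fix monomials $m_\alpha$ which form a basis. Then the products
\[
b=m_\alpha Q_0^{e_0}\cdots Q_{n-1}^{e_{n-1}}
\]
of degree $d$ form a $\bZ_p$-basis $\cB_d$ of $V_d$. For $0\leq i\leq n$ we put
\[
t_i(Q_j)=\max(p^i-p^j,0),\qquad t_i(b)=\sum_je_jt_i(Q_j).
\]
Thus $t_0(b)=0$ and $t_n(b)=\deg b-O(1)$.

Let $1\leq i<n$. We write $y=(x_1,\ldots,x_i)$, $z=(x_{i+1},\ldots,x_n)$ and $\nu=\nu_i$. The superscripts $y$ and $z$ refer to the above constructions in these variables. Let $P=K\cap\nu(p)^{-1}K\nu(p)$, which is the stabilizer in $K$ of the ideal $(p,y)$. Put
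\[
L_j=(Q_0^z)^{p^i}Q_j^y\quad(j<i),\qquad L_j=(Q_{j-i}^z)^{p^i}\quad(i\leq j<n).
\]
The polynomial $L_j$ is homogeneous of degree $t_i(Q_j)$ in $y$. For $0<\tau<1$, let $|\cdot|_\tau$ be the Gauss norm for which the variables $y$ have norm $p^{-\tau}$ and the variables $z$ have norm one. It is invariant under $P$.

\begin{lem}\label{norm}
Let $1\leq i<n$.
\begin{enumerate}
\item For $\kappa\in K$, the polynomial $\kappa Q_j$ lies in $(p,y)^{t_i(Q_j)}$, and its part of degree $t_i(Q_j)$ in $y$ is congruent to $L_j$ modulo $p$.
\item There is a constant $C$ such that, for all $d$, all $0<\tau<1$ and all $v=\sum_{b\in\cB_d}v_bb$,
\[
\max_{\kappa\in P\backslash K}|\kappa v|_\tau\leq\max_b|v_b|p^{-\tau t_i(b)}\leq C\max_{\kappa\in P\backslash K}|\kappa v|_\tau.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Exactly $p^i$ of the forms $\kappa\ell$ lie in $(p,y)$, and each term of $\kappa Q_j$ omits only $p^j$ forms. This gives the first assertion of (1). For the second we work modulo $p$, where $\kappa Q_j=Q_j$. Put $\theta(X)=\sum_aQ_a^yX^{p^a}$. This polynomial is additive, so $\prod_\ell(X+\ell)=\sum_cQ_c^z(\theta(z))\theta(X)^{p^c}$ and
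\[
Q_j=\sum_{a+c=j}Q_c^z(\theta(z))(Q_a^y)^{p^c}.
\]
The factor $(Q_a^y)^{p^c}$ has degree $p^{i+c}-p^j$, and $\theta(z)\equiv z^{p^i}$ modulo $(y)$. Hence the part of lowest degree in $y$ comes from $c=\max(0,j-i)$ and equals $L_j$.

By (1) we have $|\kappa Q_j-L_j|_\tau<|L_j|_\tau=p^{-\tau t_i(Q_j)}$, which gives the first inequality of (2). For a polynomial $c$ in $n$ variables, let $\|c\|$ be its Gauss norm for the radii $|L_j|_\tau$. The field $\bF_p(L_0,\ldots,L_{n-1})$ is generated by the $Q_j^y$ and the $(Q_j^z)^{p^i}$. So $\bF_p(x)$ has degree
\[
p^{i(n-i)}\,\#\GL_i(\bF_p)\,\#\GL_{n-i}(\bF_p)=\#\GL_n(\bF_p)/[K:P]
\]
over it. Choose monomials $u_\beta$ forming a basis of this field extension. The products $L^eu_\beta$ are homogeneous in $y$ and linearly independent modulo $p$. Therefore, for all $\kappa\in K$,
\begin{equation}\label{gauss}
\Bigl|\sum_\beta c_\beta(\kappa Q)u_\beta\Bigr|_\tau=\max_\beta\|c_\beta\|\,|u_\beta|_\tau.
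\end{equation}

Let $\epsilon$ be the product of the forms $\ell$ outside $(p,y)$. Then $|\epsilon|_\tau=1$, and $|\kappa\epsilon|_\tau\leq p^{-\tau}$ for $\kappa\notin P$. Fix $N>\max\deg u_\beta$ and representatives $\kappa$ of $P\backslash K$, and put $h_{\kappa,\beta}=\kappa^{-1}(\epsilon^Nu_\beta)$. For another representative $\kappa'$ we have $|\kappa'h_{\kappa,\beta}|_\tau<|u_\beta|_\tau$. Consider $v=\sum c_{\kappa,\beta}(Q)h_{\kappa,\beta}$, and apply (\ref{gauss}) to a $\kappa$ at which $\|c_{\kappa,\beta}\||u_\beta|_\tau$ is largest. We obtain
\[
\max_\kappa|\kappa v|_\tau\geq p^{-N}\max_{\kappa,\beta}\|c_{\kappa,\beta}\|.
\]
Each $h_{\kappa,\beta}$ is a $\bZ_p[Q]$-linear combination of the $m_\alpha$, so the second inequality of (2) holds for such $v$ with $C=p^N$. We also see that the $h_{\kappa,\beta}$ are linearly independent over $\Qpbar(Q)$, and by their number they form a basis of $\Qpbar(x)$. Hence any polynomial takes the above form after multiplication by some $c(Q)\neq0$. This multiplies all three terms in (2) by $\|c\|$, and the lemma follows.
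\end{proof}

The products $b^yb^z$ of total degree $k$ form another $\bZ_p$-basis of $V_k$. We put
\[
\rho(b^yb^z)=t_1(b^z)-p\,(\deg b^y-t_{i-1}(b^y)),
\]
and let $Y(u)\subseteq V_k$ be the span of the products with $\rho\geq u$.

\begin{lem}\label{count}
\begin{enumerate}
\item The points $k^{-1}(t_i(b))_{1\leq i<n}$ for $b\in\cB_k$ become equidistributed with respect to $\mu_0$. For $1\leq i<n$, the number of $b\in\cB_k$ with $t_i(b)$ in a given interval of length $O(\delta)$ is $O(\delta k^{n-2})$.
\item If $u=O(\delta)$, then $[K:P]\dim Y(u)=\dim V_k+O(\delta k^{n-2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a_l(b)=t_l(b)-t_{l-1}(b)=(p^l-p^{l-1})(e_0+\cdots+e_{l-1})$. The linear map $e\mapsto a$ sends $\bR_{\geq0}^n$ bijectively onto the cone over $\Delta_n$. For each $\alpha$, the exponents $e$ occurring in $\cB_k$, if there are any, are the points of a translate of a fixed lattice in a simplex of dimension $n-1$ and of size proportional to $k-\deg m_\alpha$. Counting lattice points gives (1).

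In the same way, the points $k^{-1}(a(b^y),a(b^z))$ are equidistributed, with error $O(1/k)$ on half-spaces, in the simplex $\Delta'$ obtained by omitting the condition $x_{i+1}\geq px_i$ from the definition of $\Delta_n$. We have $\rho=a_1(b^z)-pa_i(b^y)+O(1)$. The vertices of $\Delta_n$ are $(0,\ldots,0,1,p,\ldots,p^{j-1})/[j]$ for $1\leq j\leq n$, so its volume is $1/[n]!$ times that of the standard simplex. For $\Delta'$ the corresponding factor is $1/([i]![n-i]!)$. Since $[K:P]=[n]!/([i]![n-i]!)$, we obtain (2).
\end{proof}

\subsection{Base change and Rankin--Selberg $L$-functions}

The space $S$ is a direct sum of spaces $(\pi^\infty)^U$, where $\pi$ runs through the automorphic representations of $G$ which are dual to $\Sym^k$ at one infinite place and trivial at the others. We use the following results.

\begin{thm}\label{known}
Let $\pi$ be such a representation with $(\pi^\infty)^U\neq0$.
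\begin{enumerate}
\item (\cite[Corollaire 5.3, Th\'eor\`emes 5.4 and 5.9]{La}, see also \cite[Theorem 2.2]{Gu}) There is an isobaric sum $\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_r$ on $\GL_n(\bA_F)$, with each $\Pi_j$ discrete and conjugate self-dual, which is the base change of $\pi$ at every place. If $\Pi$ is cuspidal, then $\pi$ has multiplicity one.
\item (\cite[Theorem 1.2]{Ca}) If $\Pi$ is cuspidal, then it is tempered at every finite place.
\item (\cite[Section 1 and Theorem 3]{Br}) Let $\Pi$ and $\Pi'$ be unitary cuspidal representations of $\GL_n(\bA_F)$ with central characters trivial on $\bR_{>0}$ and analytic conductors at most $\mathcal{C}\geq2$. Then $L(s,\Pi\times\Pi'^\vee)$ is entire unless $\Pi=\Pi'$. In that case its only pole in $\mathrm{Re}(s)>0$ is simple, at $s=1$, with residue $\gg\mathcal{C}^{-O(1)}$. In both cases $(s-1)L(s,\Pi\times\Pi'^\vee)\ll(\mathcal{C}(2+|s|))^{O(1)}$ for $3/4\leq\mathrm{Re}(s)\leq2$.
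\end{enumerate}
\end{thm}

We write $S=\bigoplus_\Pi S_\Pi$ according to the base change. Each $T_i$ acts on $S_\Pi$ by a scalar, and the roots of the Hecke polynomial are $p^{(n-1)/2}$ times the Satake parameters of $\Pi$ at the chosen place above $\frp$. Base change is injective on the $U_v$-spherical representations at an inert place $v$, so $\Pi$ determines $\pi$. The dimension of $\pi_v^{U_v}$ is bounded in terms of $U_v$ (\cite{Be}). Hence $\dim S_\Pi=O(1)$ for cuspidal $\Pi$.

\section{Orthogonality via the Lang map}\label{SecOrth}

The aim of this section is the following refinement of the first inequality in (\ref{form}).

\begin{thm}\label{orth}
There is a constant $C_0\geq0$ with the following property. Let $d\leq k$, $0\leq i\leq n$ and $t\in\bR$. If $v$ lies in the span of $\{b\in\cB_d\mid t_i(b)\geq t\}$, then
\[
|v|\leq k^{C_0}\max\{|\langle v,b\rangle|\mid b\in\cB_d,\ t_i(b)\geq t-\delta\}.
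\]
\end{thm}

Let $A=\bZ_p[g_{ab},\det^{-1}]$ be the coordinate ring of $\GL_n$, and give $A[1/p]$ the norm with unit ball $A$. An element $f$ has \emph{degree at most $R$} if $\det^Rf$ is a polynomial of total degree at most $(n+1)R$. Let $I:A[1/p]\to\bQ_p$ be the translation invariant linear form with $I(1)=1$. On functions with rational coefficients it is the Haar integral over the compact group $\mathrm{U}(n)$.

\begin{lem}\label{haar}
If $f\in A$ has degree at most $R$, where $R\geq2$, then $|I(f)|\leq R^{O(1)}$.
\end{lem}

\begin{proof}
For $1\leq j<n$, let $u_j$ be a random element of $\mathrm{SU}(2)$ acting on the coordinates $j$ and $j+1$, with density $j(\beta\bar\beta)^{j-1}$, where $\beta$ is an off-diagonal entry. Let $g'$ be Haar distributed in $\mathrm{U}(n-1)\times\mathrm{U}(1)$, and take all of these independent. The last column of $u_1\cdots u_{n-1}$ is uniformly distributed on the unit sphere, so $u_1\cdots u_{n-1}g'$ is Haar distributed in $\mathrm{U}(n)$. By induction, the integral of a monomial of degree at most $R$ is an integral linear combination of products of $n(n-1)/2$ numbers $\int_0^1r^a(1-r)^bdr$ with $a+b=O(R)$. The denominator of such a number divides $\mathrm{lcm}(1,\ldots,a+b+1)$, whose $p$-part is $O(R)$.
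\end{proof}

Let $A^\dagger$ be the weak completion of $A$. It consists of the sums $\sum p^jf_j$ where $f_j\in A$ has degree bounded linearly in $j$. We say that $f\in A^\dagger$ has \emph{size $O(R)$} if, for every $j$, it is congruent modulo $p^j$ to an element of $A$ of degree $O(R+j)$. A product of $O(R)$ elements from a fixed finite subset of $A^\dagger$ has size $O(R)$. By Lemma \ref{haar}, the formula $I(\sum p^jf_j)=\sum p^jI(f_j)$ extends $I$ to $A^\dagger$, and
\begin{equation}\label{small}
|I(f)|\leq p^{-j}(R+j)^{O(1)}\quad\text{if $f\in p^jA^\dagger$ has size $O(R)$}.
\end{equation}

Let $g^{(p)}$ be the matrix $(g_{ab}^p)$ and put $\cL(g)=g^{-1}g^{(p)}$. Since $\det g^{(p)}\equiv(\det g)^p\bmod p$, this defines an endomorphism $\cL^*$ of $A^\dagger$, and $\cL^*$ preserves size $O(R)$. Modulo $p$ it is the Lang map, which is the finite \'etale quotient by the left action of $\GL_n(\bF_p)$.

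\begin{lem}\label{trace}
There exist $c\in\bQ_p^\times$ and a $\bZ_p$-linear map $\Tr:A^\dagger\to A^\dagger$ preserving size $O(R)$ such that
\[
I(h\,\cL^*\phi)=c\,I(\Tr(h)\,\phi)\qquad(h,\phi\in A^\dagger).
\]
\end{lem}

\begin{proof}
We use the theory of Monsky and Washnitzer (\cite[Sections 6 and 8]{MW}, \cite[Section 3]{vdP}). As $\cL^*$ lifts a finite flat map of smooth varieties, $A^\dagger$ is finite over $\cL^*A^\dagger$, and there is a trace map on differential forms which commutes with $d$, is linear over $\cL^*A^\dagger$, and whose composite with $\cL^*$ is multiplication by the degree. Let $\omega$ be an invariant generator of the forms of top degree, and write the trace of $h\omega$ as $\Tr(h)\omega$. Then $\Tr(h\cL^*\phi)=\Tr(h)\phi$.

Choose generators $h_1=1,h_2,\ldots,h_r$ of $A^\dagger$ over $\cL^*A^\dagger$, and express multiplication by each $g_{ab}$ and by $\det^{-1}$ on them by a matrix. Multiplying these matrices, we write any element of $A$ of degree at most $R$ as $\sum h_a\cL^*\phi_a$ with $\phi_a$ of size $O(R)$. Hence $\Tr$ preserves size $O(R)$.

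The exact forms of top degree are the sums of forms $(Xf)\omega$, with $X$ a left invariant vector field, and $I(Xf)=0$. So $I\circ\Tr$ also kills every $Xf$. By complete reducibility, $A[1/p]$ is spanned by $1$ and the elements $Xf$. Thus $I\circ\Tr=c'I$ on $A$ for some $c'$, and by (\ref{small}) this also holds on $A^\dagger$. The image of $\Tr$ contains a non-zero constant, so $c'\neq0$ and we put $c=1/c'$.
\end{proof}

Now let $1\leq i<n$. For $\phi$ in $A[1/p]$ or in $A/pA$, let $w(\phi)$ be the order at $s=0$ of $\phi(g_1\nu(s)g_2)$ for generic $g_1,g_2$. This is a valuation, and $w(\phi)\geq-O(R)$ if $\phi$ has degree at most $R$. For a polynomial $\phi$ in the $g_{ab}$, it is the order of vanishing along the variety of matrices of rank $n-i$. In particular, a partial derivative lowers it by at most one.

\begin{lem}\label{lang}
For $0\leq j<n$ there is a polynomial $q_j\in\bZ_p[g_{ab}]$ with $(p-1)w(q_j)\geq t_i(Q_j)$ such that $q_j(\cL(g))$ is congruent modulo $p$ to the value of $Q_j$ on the first column of $g$.
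\end{lem}

\begin{proof}
We first work in characteristic $p$. The value of $Q_j$ on the first column is left invariant under $\GL_n(\bF_p)$, so it equals $\bar q(\cL(g))$ for some $\bar q\in A/pA$. Let $\Psi(g_1,g_2)$ be the coefficient of $s^{w(\bar q)}$ in $\bar q(g_1\nu(s)g_2)$. Let $Z$ be the centralizer of $\nu$. Let $N_1$ and $N_2$ be the groups of those $u$ for which $\nu(s)^{-1}u\nu(s)$, respectively $\nu(s)u\nu(s)^{-1}$, tends to $1$ as $s\to0$. Then
\[
\Psi(g_1l_1u_1,u_2l_2g_2)=\Psi(g_1l_1l_2,g_2)\qquad(l_a\in Z,\ u_a\in N_a).
\]
Choose $g_1,g_2$ over $\bar\bF_p$ such that $\Psi(g_1,g_2)\neq0$ and $g_2^{(1/p)}g_1$ lies in the open cell $N_2ZN_1$. Then there is an element $g$ of $ZN_1g_1^{-1}\cap ZN_2g_2^{(1/p)}$, and we may multiply it on the left by any element of $Z$. By Lang's theorem for $Z$, we can arrange that $\Psi(g^{-1},g^{(p)})=\Psi(g_1,g_2)$. For this $g$, the function
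\[
\bar q(\cL(\nu(s)g))=\bar q(g^{-1}\nu(s^{p-1})g^{(p)})
\]
has order exactly $(p-1)w(\bar q)$ at $s=0$. By Lemma \ref{norm} (1), this order is at least $t_i(Q_j)$. The same argument with $i=1$ shows that $\bar q$ has no pole along $\det=0$, so it is a polynomial.

Over any field, the ideal of the polynomials vanishing to order at least $m$ along the matrices of rank $n-i$ is generated by the products of minors whose sizes $a_1,a_2,\ldots$ satisfy $\sum_l\max(a_l-n+i,0)\geq m$ (\cite[Theorem 10.4]{BV}). Hence $\bar q$ has a lift $q_j$ with $w(q_j)\geq w(\bar q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
We may assume $|v|=1$, and thus $t\leq k$. If $i\in\{0,n\}$ or $t\leq0$, the maximum runs over all of $\cB_d$ and (\ref{form}) applies. Suppose that $1\leq i<n$ and $t>0$.

Put $\iota(g)=(g^\tp)^{-1}$. In this proof, $x$ and $\xi$ denote the first columns of $g$ and $\iota(g)$. Define $\pr:A[1/p]\to V_d[1/p]$ by
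\[
\langle u,\pr(f)\rangle=\tbinom{d+n-1}{n-1}I(u(\xi)f)\qquad(u\in V_d).
\]
On $\mathrm{U}(n)$ we have $\xi=\bar x$, and integration over the sphere gives $\pr(u(x))=u$. By the invariance of $I$, the map $\pr$ sends $f(\gamma^\tp g)$ to $\gamma\,\pr(f)$. By Lemma \ref{haar} and (\ref{form}), it has norm at most $k^{O(1)}$ on the functions of degree $O(k)$.

Let $b\in\cB_d$. Write $Q_j(x)=\cL^*q_j+pr_j$ with $r_j\in A$ and expand $b(x)$ by the binomial theorem. Modulo $p^M$, only the terms with fewer than $M$ factors $r_j$ remain. The same applies to $b(\xi)$, since $\cL\circ\iota\equiv\iota\circ\cL\bmod p$ gives $Q_j(\xi)\equiv\cL^*(q_j\circ\iota)\bmod pA^\dagger$. We obtain congruences
\begin{equation}\label{expand}
b(x)\equiv\sum h\,\cL^*\phi,\qquad b(\xi)\equiv\sum h'\,\cL^*(\phi'\circ\iota)\pmod{p^MA^\dagger}.
\end{equation}
Here the sums are finite, the elements $h,h'\in A$ have degree $O(M)$, and $\phi,\phi'\in\bZ_p[g_{ab}]$ have degree $O(k)$ and satisfy $w(\phi),w(\phi')\geq t_i(b)/(p-1)-O(M)$.

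By (\ref{form}), there is $b_0\in\cB_d$ with $|\langle v,b_0\rangle|\geq1$. Put $m=t/(p-1)-C_1M$, with a large constant $C_1$. The Peter--Weyl decomposition of $A[1/p]$ under $\GL_n\times\GL_n$ is multiplicity free, and the subspace $A^+=\{\phi\mid w(\phi)\geq m\}$ is stable. So $A^+$ is a sum of Peter--Weyl components. Let $A^-$ be the sum of the others. Schur orthogonality gives
\begin{equation}\label{schur}
I(\phi^-\cdot(\phi^+\circ\iota))=0\qquad(\phi^\pm\in A^\pm).
\end{equation}
In the expansion (\ref{expand}) of $b_0(x)$, write each $\phi$ as $\phi^++\phi^-$ with $\phi^\pm\in A^\pm$. The component of $\phi$ attached to an irreducible character $\chi$ is the integral of $\chi(1)\chi(g'^{-1})\phi(g'g)$ over $g'$. Hence, by Lemma \ref{haar}, the $\phi^\pm$ are polynomials of degree $O(k)$ and norm at most $k^{O(1)}$. Put
\[
f^\pm=\sum h\,\cL^*\phi^\pm,\qquad v^\pm=\pr(f^\pm).
\]
Then $|v^\pm|\leq k^{O(1)}$ and $|b_0-v^+-v^-|\leq k^{O(1)}p^{-M}$.

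We first claim that $|\langle v,v^-\rangle|\leq k^{O(1)}p^{-M}$. By (\ref{small}), (\ref{expand}) and Lemma \ref{trace}, it is enough to prove this bound for the numbers
\[
I(\Tr(hh')\,\phi^-\cdot(\phi'\circ\iota)),\qquad w(\phi')\geq t/(p-1)-O(M).
\]
Modulo $p^M$ we have $\Tr(hh')\equiv h''\circ\iota$ with $h''\in A$ of degree $O(M)$. If $C_1$ is large enough, then $h''\phi'\in A^+$, and the claim follows from (\ref{schur}) and (\ref{small}). Consequently $|\langle v,v^+\rangle|\geq1$.

Next we estimate the coordinates of $v^+$. Let $\kappa\in K$. The part of $\kappa v^+$ of degree $r$ in $y$ is the image under $\pr$ of the coefficient of $s^r$ in $f^+(\kappa^\tp\nu(s)g)$. Since $(\kappa^\tp g)^{(p)}\equiv\kappa^\tp g^{(p)}\bmod p$ as matrices of polynomials, we have
\[
\cL(\kappa^\tp\nu(s)g)=g^{-1}\nu(s^{p-1})g^{(p)}+ps^{-1}E
\]
for a matrix $E$ over $A[s]$. Expand $\phi^+$ by Taylor's formula around the first summand. The terms of order at least $M$ have norm at most $k^{O(1)}p^{-M}$. The other terms have order at least $(p-1)(m-M)-M$ in $s$. The factors $h(\kappa^\tp\nu(s)g)$ have order at least $-O(M)$. Hence there is a constant $C_2$ such that the part of $\kappa v^+$ of degree less than $t-C_2M$ in $y$ has norm at most $k^{O(1)}p^{-M}$.

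Take $\tau=k^{-1/2}$. Then $\tau t\leq M$ and $\tau M=O(1)$, so $|\kappa v^+|_\tau\leq k^{O(1)}p^{-\tau t}$ for every $\kappa$. By Lemma \ref{norm} (2), the coordinate of $v^+$ at any $b$ with $t_i(b)<t-\delta$ has absolute value at most $k^{O(1)}p^{-k^{1/6}}$. These coordinates contribute less than one to $|\langle v,v^+\rangle|$. As $|v^+|\leq k^{O(1)}$, some $b$ with $t_i(b)\geq t-\delta$ satisfies $|\langle v,b\rangle|\geq k^{-O(1)}$.
\end{proof}

We also need the corresponding statement for the spaces $Y(u)$.

\begin{cor}\label{orthY}
Let $1\leq i<n$ and $v\in Y(u)$. Then the linear form $\langle v,\cdot\rangle$ on $Y(u-(p+1)\delta)$ has norm at least $k^{-O(1)}|v|$.
\end{cor}

\begin{proof}
Let $V^{\geq t}\subseteq V_d$ be the span which appears in Theorem \ref{orth}. By duality, that theorem gives a linear map $\pi_t:V_d\to V^{\geq t-\delta}$ of norm at most $k^{O(1)}$ such that $\langle v_1,\pi_tv_2\rangle=\langle v_1,v_2\rangle$ for $v_1\in V^{\geq t}$ and $v_2\in V_d$. We take $\pi_0=1$ and $\pi_{k+1}=0$.

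Parts of different degrees in $y$ are orthogonal, so we may work in $V_r^y\otimes V_{k-r}^z$. There the form is $\binom{k}{r}^{-1}$ times the tensor product of the two forms. Let $\pi^y_t$ and $\pi^z_t$ be the above maps for the labels $t_{i-1}(b^y)$ and $t_1(b^z)$, and put
\[
\pi=\sum_{j=0}^k\pi^y_{r+(u-j)/p}\otimes(\pi^z_j-\pi^z_{j+1}).
\]
This map has norm at most $k^{O(1)}$, and its image lies in $Y(u-(p+1)\delta)$. Suppose that $\rho(b^yb^z)\geq u$, and pair $b^yb^z$ with the image of the $j$-th term. The result is zero if $j<t_1(b^z)$. Otherwise $t_{i-1}(b^y)\geq r+(u-j)/p$. In both cases the first factor of this term can be replaced by the identity, and then the sum telescopes. Thus $\langle v,\pi v'\rangle=\langle v,v'\rangle$ for all $v'$, and the corollary follows from (\ref{form}).
\end{proof}

\section{Distribution of the slopes}

We now return to the global situation and prove the results stated in Section \ref{intro}. Let $J$ be a set of representatives of $G(F^+)\backslash G(\bA_{F^+}^\infty)/U$. Evaluation identifies $S_k$ with $V_k^J$. We give $S$ the maximum norm, the sum of the forms $\langle\ ,\ \rangle$, and the orthonormal basis $\cB$ which consists of one copy of $\cB_k$ for each element of $J$.

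Fix $i$ with $1\leq i<n$. The cosets in $K\nu(p)K/K$ are represented by $\kappa\nu(p)$ with $\kappa\in K/P^\tp$. Right multiplication by $\nu(p)$ is a bijection from the set $\cE$ of double cosets of level $U^\frp P^\tp$ to the set of double cosets of level $U^\frp P$. Hence
\begin{equation}\label{edges}
\langle T_if,f'\rangle=\sum_{e\in\cE}\langle\nu(p)\kappa_ef(j_e),\kappa'_ef'(j'_e)\rangle,
\end{equation}
where $\kappa_e,\kappa_e'\in K$, and both $e\mapsto(j_e,P\kappa_e)$ and $e\mapsto(j'_e,P\kappa'_e)$ are bijections $\cE\to J\times P\backslash K$. Moreover, Lemma \ref{norm} (1) and the definition of $T_i$ give
\begin{equation}\label{hodge}
T_ib\in p^{t_i(b)}S_k\qquad(b\in\cB).
\end{equation}

For $f\in S$, put $f^\sharp=\sum_{b\in\cB}\langle f,b\rangle b$, so that $|f|\leq|f^\sharp|\leq k^n|f|$. Fix $\sqrt p$, let $D$ be the operator with $Db=p^{t_i(b)/2}b$, and define an operator $\Theta$ by
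\[
(T_if)^\sharp=D\Theta Df.
\]

\begin{lem}\label{theta}
The entries of $\Theta$ satisfy $|\Theta_{b',b}|\leq k^np^{-|t_i(b)-t_i(b')|/2}$. There is a subspace $S^\flat\subseteq S$ of codimension $O(\delta k^{n-2})$ such that $|\Theta f|\geq k^{-O(1)}|f|$ for $f\in S^\flat$.
\end{lem}

\begin{proof}
Define $R:S\to V_k^\cE$ by $(Rf)_e=\nu(\sqrt p)\kappa_e(D^{-1}f)(j_e)$, and define $R'$ in the same way using $\kappa_e'$ and $j_e'$. By (\ref{edges}) we have $\Theta_{b',b}=\langle Rb,R'b'\rangle$. By Lemma \ref{norm} (1), the parts of $Rb$ and $R'b$ of degree $r$ in $y$ have norm at most $p^{-|r-t_i(b)|/2}$. This proves the first assertion.

Lemma \ref{norm} (2) with $\tau=1/2$ gives $C^{-1}|f|\leq|Rf|\leq|f|$. By Lemma \ref{norm} (1), the polynomial $p^{-t_i(Q_j)/2}\nu(\sqrt p)\kappa Q_j$ is congruent to $L_j$ modulo $\sqrt p$. So, modulo $p^M$, each component of $Rb$ is a sum of monomials in the $L_j$ multiplied by integral polynomials of degree $O(M)$. Multiplication by $L_j$ sends each basis element $b^yb^z$ to a basis element. It does not decrease $\rho$: for $j<i$ it adds $p^i(p-1)-p(p^i-p^{i-1})=0$, and for $j\geq i$ it changes only $b^z$. It follows that $R$ differs by a map of norm at most $p^{-M}$ from a map $R_0:S\to Y(-\delta)^\cE$. The same holds for $R'$, with a map $R'_0$.

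Put $Y=Y(-(p+2)\delta)^\cE$. By Corollary \ref{orthY}, the linear form $\langle R_0f,\cdot\rangle$ on $Y$ has norm at least $k^{-O(1)}|f|$. Choose a decomposition $Y=R_0'(S)\oplus Y'$ which is orthogonal for the norm. Since $R_0'$ is injective, Lemma \ref{count} (2) gives $\dim Y'=O(\delta k^{n-2})$. Let $S^\flat$ be the space of those $f$ with $\langle R_0f,Y'\rangle=0$. For such $f$ the norm of $\langle R_0f,\cdot\rangle$ is attained on $R_0'(S)$, and the second assertion follows.
\end{proof}

We write $f_{\leq t}$ for the projection of $f$ to the span of the $b\in\cB$ with $t_i(b)\leq t$, and similarly for other inequalities. We call $f$ \emph{$t$-transversal} if $|f|\leq k^{C_0+n}|f_{\leq t}|$, with $C_0$ as in Theorem \ref{orth}. The next lemma says that these vectors nearly form an invariant cone for $T_i$.

\begin{lem}\label{cone}
Let $Z\subseteq S$ be a subspace consisting of $t$-transversal vectors. Then there is a subspace $Z'\subseteq Z$ of codimension $O(\delta k^{n-2})$ such that, for all $f\in Z'$, the vector $T_if$ is $t$-transversal and $|T_if|\geq p^{-t}|f|$.
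\end{lem}

\begin{proof}
Let $Z'$ consist of the $f\in Z$ with $Df\in S^\flat$ and $f_{\leq t}=f_{\leq t-3\delta}$. Lemmas \ref{count} (1) and \ref{theta} bound its codimension. Take $f\neq0$ in $Z'$, and put $f_1=Df$ and $f_2=\Theta f_1$. Then
\[
|f_1|\geq k^{-O(1)}p^{-(t-3\delta)/2}|f|,\qquad|(f_1)_{>t-3\delta}|\leq p^{-t/2}|f|.
\]
By Lemma \ref{theta},
\[
|f_2|\geq k^{-O(1)}|f_1|,\qquad|(f_2)_{>t-2\delta}|\leq k^{O(1)}p^{-\delta/2}|f_1|.
\]
Hence $|f_2|=|(f_2)_{\leq t-2\delta}|$. Put $f'=T_if$. Since $f'^\sharp=Df_2$, we obtain
\[
|f'^\sharp|\geq p^{-(t-2\delta)/2}|f_2|,\qquad|(f'^\sharp)_{\geq t-\delta}|\leq p^{-\delta/2}|f'^\sharp|.
\]
The lower bounds combine to $|f'|\geq k^{-O(1)}p^{5\delta/2-t}|f|\geq p^{-t}|f|$. Finally, Theorem \ref{orth} applied to $f'_{>t}=f'-f'_{\leq t}$ gives
\[
|f'_{>t}|\leq k^{C_0}|((f'_{>t})^\sharp)_{\geq t-\delta}|\leq k^{C_0+n}\max(p^{-\delta/2}|f'|,|f'_{\leq t}|).
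\]
As $k^{C_0+n}p^{-\delta/2}<1$, the vector $f'$ is $t$-transversal.
\end{proof}

To turn this into a statement on eigenvalues, we bound the projections $f\mapsto f_\Pi$ to the spaces $S_\Pi$.

\begin{prop}\label{cong}
There are a constant $C_3$ and, for each $k$, a set $\cP$ of cuspidal $\Pi$ occurring in $S$ and numbers $\eta_\Pi\geq0$ for $\Pi\in\cP$, with the following properties.
\begin{enumerate}
\item If $S_\Pi\neq0$ and the eigenvalues of $T_1,\ldots,T_{n-1}$ on $S_\Pi$ all have valuation greater than $C_3$, then $\Pi\in\cP$.
\item For $f\in\bigoplus_{\Pi\in\cP}S_\Pi$, we have $|f_\Pi|\leq p^{\eta_\Pi}|f|$.
\item $\sum_{\Pi\in\cP}\eta_\Pi=O(\#\cP\cdot k\log k)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_r$ occur in $S$. The exponents of its infinitesimal character are independent of $k$, except for the pair $\pm(k+(n-1)/2)$ at one complex place. By conjugate self-duality this pair belongs to a single summand, say $\Pi_1$. This summand is cuspidal, because in a non-cuspidal discrete representation every exponent differs by one from another exponent (\cite{MoW}). The other summands have bounded level, and their infinitesimal characters lie in a fixed finite set. By Harish-Chandra's finiteness theorem, they belong to a finite set independent of $k$. So there is a finite Galois stable set $\Xi\subseteq\bar\bQ^\times$, independent of $k$, which contains a root of the Hecke polynomial of every non-cuspidal $\Pi$. Let $\cP$ be the set of those $\Pi$ whose Hecke polynomial has no root in $\Xi$. The eigenvalues of $T_n$ have valuation $k$, so (1) follows from the Newton polygon.

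The substitution $\varphi(g)=g_\frp f(g)$ gives an $F$-structure on $S$. It consists of the right $U$-invariant functions $\varphi$ with values in $\Sym^kF^n$ such that $\varphi(\gamma g)=\gamma\varphi(g)$ for $\gamma\in G(F^+)$. Fix an $\cO_F$-lattice $\Lambda\subseteq F^n$ stable under $U$. Let $\Sigma$ be the set of primes $\frq\nmid p$ of $F$ which are split over $F^+$ and at which $\Lambda$ is self-dual and $U$ is hyperspecial. For $\frq\in\Sigma$, the usual Hecke operators $T_{\frq,1},\ldots,T_{\frq,n}$ preserve $S_k$. Both they and the $T_i$ are defined over $F$, so $\bigoplus_{\Pi\in\cP}S_\Pi$ is also defined over $F$. The operator $N(\frq)^kT_{\frq,j}$ preserves the $\cO_F$-lattice given by $\varphi(g)\in\Sym^k(g\Lambda)$, and thus its eigenvalues are algebraic integers. Since $G(F^+)$ acts unitarily under every embedding $F\to\bC$, every conjugate of an eigenvalue of $T_{\frq,j}$ has modulus at most the number of cosets, which is $N(\frq)^{O(1)}$.

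Let $\lambda=(\lambda_\frq)_{\frq\in\Sigma}$ be a finitely supported family of partitions with at most $n$ parts, and put $N(\lambda)=\prod N(\frq)^{|\lambda_\frq|}$. Let $s_\lambda(\Pi)$ be the product over $\frq$ of the values of the Schur polynomials $s_{\lambda_\frq}$ at the Satake parameters of $\Pi_\frq$. Expressing Schur polynomials by elementary symmetric polynomials, we see that
\[
a_\lambda(\Pi)=N(\lambda)^{k+(n-1)/2}s_\lambda(\Pi)
\]
is the eigenvalue on $S_\Pi$ of a polynomial over $\bZ$ in the operators $N(\frq)^kT_{\frq,j}$. It is therefore an algebraic integer, and its conjugates have modulus at most $N(\lambda)^{k+O(1)}$.

For $\Pi,\Pi'\in\cP$, Cauchy's identity shows that $\sum_\lambda s_\lambda(\Pi)\overline{s_\lambda(\Pi')}N(\lambda)^{-s}$ is the product over $\Sigma$ of the Euler factors of $L(s,\Pi\times\Pi'^\vee)$. Almost all primes outside $\Sigma$ have residue degree at least two over $\bQ$. By Theorem \ref{known} (2), the product of the omitted factors and its inverse are holomorphic and uniformly bounded for $\mathrm{Re}(s)\geq3/4$. The analytic conductors are at most $k^{O(1)}$, and the central characters are trivial on $\bR_{>0}$ by conjugate self-duality. Fix a smooth function $\psi\geq0$ with support in $[1,2]$ and integral one. Mellin inversion and Theorem \ref{known} (3) give
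\[
\sum_\lambda\psi(N(\lambda)/X)s_\lambda(\Pi)\overline{s_\lambda(\Pi')}=r_{\Pi,\Pi'}X+O(k^{O(1)}X^{3/4}),
\]
where $r_{\Pi,\Pi}\geq k^{-O(1)}$ and $r_{\Pi,\Pi'}=0$ for $\Pi\neq\Pi'$. Since $\#\cP=O(k^{n-1})$, this matrix is strictly diagonally dominant when $X$ is a sufficiently large fixed power of $k$. Hence the matrix $(a_\lambda(\Pi))$, with $N(\lambda)\leq2X$, has a non-zero minor $\mathfrak{d}$ of size $\#\cP$. The group $\mathrm{Gal}(\bar\bQ/F)$ permutes the systems of eigenvalues indexed by $\cP$, so $\mathfrak{d}^2\in\cO_F$. Bounding the norm of $\mathfrak{d}^2$ at the infinite places, we obtain
\[
v_p(\mathfrak{d})=O(\#\cP\cdot k\log k).
\]

Let $\cO$ be the ring of integers of a finite extension of $\bQ_p$ which contains all the eigenvalues and whose residue field has more than $\#\cP$ elements. Let $\bT\subseteq\cO^\cP$ be the $\cO$-algebra generated by the $T_{\frq,j}$. For lattices $\Lambda_1\supseteq\Lambda_2$, write $[\Lambda_1:\Lambda_2]$ for the valuation of the determinant of the inclusion. Then $[\cO^\cP:\bT]\leq v_p(\mathfrak{d})$. Let $\eta_\Pi$ be the least valuation of a scalar which multiplies the idempotent of $\Pi$ into $\bT$. Since the $T_{\frq,j}$ have norm at most one, (2) holds.

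It remains to apply the classical conductor inequality, whose proof we recall. Let $\bT^\vee$ be the dual lattice for the standard pairing on $\cO^\cP$. Its projection to the coordinate $\Pi$ is the fractional ideal of valuation $-\eta_\Pi$. By the size of the residue field, one element $\omega\in\bT^\vee$ generates all these projections. From $\bT\omega\subseteq\bT^\vee\subseteq\cO^\cP\omega$ we obtain
\[
\sum_\Pi\eta_\Pi=[\cO^\cP\omega:\bT^\vee]+[\bT^\vee:\cO^\cP]\leq2[\cO^\cP:\bT].
\]
This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the distributions of the points $k^{-1}(v_p(T_i(f)))_{1\leq i<n}$ on the compact space $[0,\infty]^{n-1}$, and let $\mu$ be any limit of a subsequence. We show that $\mu=\mu_0$. For $\sigma\in\bR^{n-1}$, put $\phi_\sigma(x)=\min_i(x_i-\sigma_i)$.

Let $u\in\bR$. Take the Gauss valuation of the polynomial $\det(X_0+\sum_{i=1}^{n-1}X_iT_i)$, where $X_0$ has valuation $uk$ and $X_i$ has valuation $-\sigma_ik$. We compute it from the eigenvalues, and we bound it from below column by column using (\ref{hodge}). By Lemma \ref{count} (1), in the limit this gives
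\begin{equation}\label{lower}
\int\min(u,\phi_\sigma)\,d\mu\geq\int\min(u,\phi_\sigma)\,d\mu_0.
\end{equation}
Taking $\sigma=0$, dividing by $u$ and letting $u$ decrease to zero, we see that $\mu$ is concentrated on $(0,\infty]^{n-1}$, as is $\mu_0$.

Next we claim that, for all $\sigma$,
\begin{equation}\label{upper}
\mu(\phi_\sigma>0)\leq\mu_0(\phi_\sigma>0).
\end{equation}
By what we have just seen, we may assume $\sigma_i\geq0$ for all $i$. Fix $\varepsilon>0$. Let $W$ be the sum of the spaces $S_\Pi$ on which $v_p(T_i)>(\sigma_i+\varepsilon)k$ for all $1\leq i<n$. For large $k$, all these $\Pi$ lie in $\cP$. Let $W'\subseteq W$ be the sum over those with $\eta_\Pi\leq k\log^2k$. By Proposition \ref{cong} (3) and the bound $\dim S_\Pi=O(1)$, we have $\dim W/W'=O(k^{n-1}/\log k)$. Put $m=\lceil\log^3k\rceil$. For large $k$ and $0\neq f\in W'$, Proposition \ref{cong} (2) gives
\begin{equation}\label{decay}
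|T_i^mf|\leq p^{k\log^2k-m(\sigma_i+\varepsilon)k}|f|<p^{-m\sigma_ik}|f|.
\end{equation}

Let $\bar W\subseteq\bar\bF_p^{\cB}$ be the reduction of the unit ball of $W'$, which has the same dimension as $W'$. Let $r_i$ be the rank of its projection to the coordinates $b$ with $t_i(b)\leq\sigma_ik$. Lifting $r_i$ vectors with independent projections, we obtain a subspace $Z\subseteq W'$ of dimension $r_i$ which consists of $\sigma_ik$-transversal vectors for the index $i$. We apply Lemma \ref{cone} $m$ times. It gives a subspace of $Z$ of codimension $O(m\delta k^{n-2})$ on which $|T_i^mf|\geq p^{-m\sigma_ik}|f|$. By (\ref{decay}) this subspace is zero, and so $r_i=o(k^{n-1})$. The common kernel of the $n-1$ projections is supported on the remaining coordinates. Therefore
\[
\dim W\leq\#\{b\in\cB\mid t_i(b)>\sigma_ik\text{ for }1\leq i<n\}+o(k^{n-1}).
\]
The set $\{\phi_\sigma>\varepsilon\}$ is open, so Lemma \ref{count} (1) yields $\mu(\phi_\sigma>\varepsilon)\leq\mu_0(\phi_\sigma>0)$. Letting $\varepsilon\to0$, we obtain (\ref{upper}).

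Translating $\sigma$ in (\ref{upper}) gives $\mu(\phi_\sigma>u)\leq\mu_0(\phi_\sigma>u)$ for all $u\in\bR$. The function $\phi_\sigma$ is bounded below. Integrating over $u<1$ and comparing with the case $u=1$ of (\ref{lower}), we see that equality holds for almost all $u<1$. By right continuity it holds for $u=0$. Thus $\mu$ and $\mu_0$ agree on all the orthants $\{x\mid x_i>\sigma_i\text{ for all }i\}$, and $\mu=\mu_0$. This is the second assertion of the theorem.

Finally, the slopes of $f$ are those of the lower convex hull of the points $(i,v_p(T_i(f))+i(i-1)/2)$ for $0\leq i\leq n$, and $v_p(T_n(f))=k$. After division by $k$ the hull depends continuously on these points. The support of $\mu_0$ consists of the partial sums of the non-decreasing sequences $x\in\Delta_n$, and for such a point the slopes of the hull are $x_1,\ldots,x_n$. The first assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
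The function $x_1+\cdots+x_i$ takes the value $[\max(i+j-n,0)]/[j]$ at the vertex $(0,\ldots,0,1,p,\ldots,p^{j-1})/[j]$ of $\Delta_n$. So it is non-constant, with maximum $[i]/[n]$, and the second assertion follows from Theorem \ref{main}. For $i=1$ we see that $[n]x_1$ is a barycentric coordinate on $\Delta_n$. Hence the region $x_1>s$ has relative volume $(1-[n]s)^{n-1}$.
\end{proof}

\end{document}
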